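# Dynamic Streaming Algorithms in the Sliding-Window Model

Claude

*Autonomous unpublished manuscript*

## Abstract

In a fully dynamic stream, items leave the data set by explicit deletions. In the sliding-window model, they leave silently, $W$ steps after they arrive. How these two models relate is a long-standing open problem. We show that algorithms for the first model can be converted into algorithms for the second, with polynomial overhead in space. We obtain the following results, stated here for constant failure probability.

- **A general simulation.** Every linear sketch of $S$ bits can be evaluated over a sliding window in $O(S(S+\log W)\,\eta^{-2}\log^5 W)$ bits. The frequencies it sees are those of the window, up to a common scaling and a factor $1\pm\eta$ in each coordinate.
  - If a problem depends only on which items are present, as $k$-center and minimum spanning tree do, the approximation guarantee is unchanged. For monotone norms it changes by a factor $1+O(\eta)$.
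  - The same holds for every dynamic streaming algorithm, linear or not, that is correct on arbitrarily long streams.
- **Lower bounds.** The quadratic dependence on $S$ is optimal up to logarithmic factors, and the perturbation of the frequencies cannot be avoided.
- **Faster simulations.** For sketches over a large prime field or over the reals we obtain polynomial update time. As an application, $k$-center with $z$ outliers in $[\Delta]^d$ can be $(1+\varepsilon)$-approximated over a sliding window in space independent of $z$, if $(1+\eta)z$ outliers are allowed.

## 1 Introduction

A clustering, or any other summary of a data stream, should usually describe only the data that is still current. Two models express this requirement.

In the *fully dynamic* (or strict turnstile) model, the stream inserts and deletes items from a universe $[N]$. An item may be present several times, and no frequency ever becomes negative. In the *sliding-window* model [9], the stream consists of insertions only, and the current data set is formed by the last $W$ items. In both models we denote the current frequency vector by $x\in\mathbb{N}^N$. A *problem* specifies which answers are acceptable for each frequency vector.

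Neither model is visibly stronger. A dynamic algorithm must handle deletions in any order, but it is told what is deleted. A sliding-window algorithm knows the order, but it cannot afford to remember the item that expires. The relation between the models is part of Problem 20 in the list of open problems in sublinear algorithms [22]. De Berg, Biabani and Monemizadeh [2] recall this problem in their work on $k$-center with $z$ outliers, where the two models behave differently. Their dynamic algorithm uses $O(k/\varepsilon^d+z)$ space up to logarithmic factors, while their sliding-window lower bound grows with $kz/\varepsilon^d$.

We give a general reduction between the models. It goes through linear sketches.

**Definition 1 (Linear sketch).** An *$S$-bit linear sketch* consists of a random homomorphism $\varphi:\mathbb{Z}^N\to G$, where $G$ is an abelian group with at most $2^S$ elements, and a randomized decoder. Both $G$ and the decoder may depend on the random choice. The sketch *solves a problem up to size $M$ with error $\delta_0$* if the following holds for every fixed $y\in\mathbb{N}^N$ with $\|y\|_1\le M$: given $\varphi(y)$, the decoder returns an answer acceptable for $y$ with probability at least $1-\delta_0$.

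Sketches given by integer matrices are included, since their counters can be reduced modulo a large number. The decoder may also receive a query that is chosen independently of the randomness. Table 1 lists our results.

| Given | Problem | Loss | Sliding-window storage | Ref. |
|---|---|---|---|---|
| insertion-only algorithm | smooth functions | $1+\varepsilon$ | $S$ | [4] |
| insertion-only algorithm | monotone subadditive functions | $2+\varepsilon$ | $S$ | [18] |
| linear sketch or dynamic algorithm | any | frequencies scaled and perturbed by $1\pm\eta$ | $S^2$ | Thms. 8, 11 |
| linear sketch or dynamic algorithm | determined by the support | none | $S^2$ | Cor. 9 |
| linear sketch | determined by the support | none | $\mathbf{\Omega(S^2/\log^2 S)}$ | Thm. 12 |
| $r$ linear forms over $\mathbb{F}_p$ | determined by the support | none | $r$ items | Thm. 14 |
| $r$ linear forms over $\mathbb{R}$ | any | frequencies perturbed by $1\pm\eta$ | $\mathrm{poly}(r)$ | Thm. 15 |

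**Table 1.** General constructions of sliding-window algorithms. The given algorithm uses $S$ bits. Upper bounds omit logarithmic factors and the dependence on the error parameters. The lower bound is in bold.

*About the storage.* We count the bits kept between updates. The random seed of the given algorithm is read-only, and we use a single copy of it. If the seed is charged, its length must be added to our bounds. Streams are fixed in advance, and failure probabilities are per query.

*About the running time.* The general simulation takes exponential time per update. The simulations in Section 6 have polynomial update time.

**Our results and relation to previous work.** The standard general tool for sliding windows is the smooth histogram of Braverman and Ostrovsky [4], which extends the exponential histogram of Datar et al. [9]. It applies to monotone real-valued functions for which two suffixes with close values keep close values forever. Krauthgamer and Reitblat [18] extended it to subadditive functions, at the cost of a factor 2. Braverman, Ostrovsky and Roytman [5] characterized the tractable sums $\sum_i g(x_i)$ for monotone $g$. Other problems have mostly needed algorithms of their own.

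Our main result, Theorem 8, assumes nothing about the problem. It need not be monotone, and its answer need not be a number. This is possible because we reproduce the distribution of the sketch itself. We add a little random noise to the frequencies in the window. The sketch of this noise has at most $S$ bits of entropy. Hence, for all but a few blocks of the stream, the noise of newer blocks hides whether the block is included, and the block can be forgotten.

Linear sketches are known for many problems, including Euclidean minimum spanning tree [10], cascaded norms [13] and high-dimensional $k$-center [14]. Any such sketch that tolerates repeated items now gives a sliding-window algorithm. Where a tailored sliding-window algorithm exists, it will usually need less space than ours.

Several ingredients have precedents. The link between entropy growth and approximate invariance is classical for random walks on groups [15]. Random noise was used by Hosseini, Lovett and Yaroslavtsev [12] to turn streaming algorithms into sketches. Our passage from dynamic algorithms to sketches (Lemma 10) is a version of the reductions of Ganguly [11], Li, Nguyen and Woodruff [19], and Ai et al. [1]. Section 6 builds on the newest-first spanning forests of Crouch, McGregor and Stubbs [8] and the spectral histogram of Braverman et al. [3].

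**Lower bounds.** Section 5 shows that the quadratic overhead and the perturbation are both needed. There is also no simulation in the opposite direction. The diameter can be approximated within a constant factor over a sliding window by storing $O(\log\sigma)$ points, where $\sigma$ is the spread [7]. In dynamic streams, any constant factor requires polynomial space, both in general metrics [17] and in Euclidean space [21].

## 2 Perturbed windows provide sliding-window algorithms

Let $n$ be the smallest power of two with $n\ge 2W$, and let $h:=\log_2 n+1$. It suffices to handle streams $a_1,a_2,\ldots$ of length at most $n$, if at any time $t$ we can answer a query for any suffix $Q=[c,t]$. Indeed, we can start a new copy of such an algorithm every $W$ steps and discard it after $2W$ steps. The window is then always a suffix of the input of one of the two live copies.

For a time interval $I$, let $x_I$ be the frequency vector of the items that arrive during $I$. Thus $x=x_Q$. The *dyadic intervals of level $\ell$*, for $0\le\ell<h$, are the intervals $[(i-1)2^\ell+1,\,i2^\ell]\subseteq[1,n]$. They form a binary tree. From now on $I$, $J$ and $K$ denote dyadic intervals. The *pieces* of $Q$ are the maximal dyadic intervals contained in $Q$. They partition $Q$, and at each level at most one piece is a left child and at most one is a right child.

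**Definition 2 (Perturbed window).** Let $m>h$ be an integer. For each dyadic interval $J$, let $\beta_{J,1},\beta_{J,2},\beta_{J,3}$ be independent uniform bits. The *perturbed window* is
$$y:=m\,x+\sum_{J\subseteq Q}(\beta_{J,1}-\beta_{J,2})\,x_J .$$

The third bit does not affect $y$, but the algorithm will use it. Each time step lies in $h$ dyadic intervals, so coordinatewise
$$(m-h)\,x\ \le\ y\ \le\ (m+h)\,x. \tag{1}$$

We write $\mathrm{TV}(\cdot,\cdot)$ for the total variation distance between the distributions of two random variables.

**Lemma 3.** Consider a linear sketch that solves a problem up to size $(m+h)W$ with error $\delta_0$. Suppose that, for every fixed $\varphi$, an algorithm reports an element $Z\in G$ with $\mathrm{TV}(Z,\varphi(y))\le\delta$. Then, with probability at least $1-\delta_0-\delta$, decoding $Z$ gives an answer that is acceptable for some vector satisfying (1).

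*Proof.* The vector $y$ is independent of the sketch and has $\|y\|_1\le(m+h)W$. Hence decoding $\varphi(y)$ gives such an answer with probability at least $1-\delta_0$. For each fixed sketch, replacing $\varphi(y)$ by $Z$ changes this probability by at most $\delta$. ∎

## 3 A sliding-window algorithm for every linear sketch

Fix a homomorphism $\varphi:\mathbb{Z}^N\to G$ with $|G|\le 2^S$ and a parameter $0<\delta<1$. Let
$$\gamma:=\frac{\delta}{h(m+2)}.$$

### 3.1 The algorithm

For a dyadic interval $I$ and $a\in\{1,2,3\}$, define
$$g_I:=\varphi(x_I),\qquad u_{I,a}:=\sum_{J\subsetneq I}\beta_{J,a}\,g_J .$$
The *noise* $Y_I$ and the *value* $V_I$ of $I$ are
$$Y_I:=u_{I,1}-u_{I,2}+(\beta_{I,1}-\beta_{I,2})\,g_I,\qquad V_I:=m\,g_I+Y_I .$$
Every dyadic interval in $Q$ lies in exactly one piece. Therefore
$$\varphi(y)=\sum_{I\text{ a piece of }Q}V_I. \tag{2}$$

We cannot afford to store the distribution of $Y_I$. We work instead with its distribution conditioned on the three sums $u_{I,a}$ up to their order. Let $\nu_I$ be the distribution of
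$$u_{I,\pi(1)}-u_{I,\pi(2)}+(b-b')\,g_I,$$
where the $u_{I,a}$ are held fixed, $\pi$ is a uniform permutation of $\{1,2,3\}$, and $b,b'$ are fresh uniform bits. The distribution $\nu_I$ depends only on $g_I$ and the multiset $\{u_{I,1},u_{I,2},u_{I,3}\}$. Each element of its support has probability at least $1/24$.

**Definition 4 (Absorption).** Let $\mathcal K$ be a set of dyadic intervals, and let $X$ be a sum of independent samples, one from $\nu_J$ for each $J\in\mathcal K$. We say that $\mathcal K$ *absorbs* $I$ if $\mathrm{TV}(X+v,\,X+v')\le\gamma$ for all $v,v'$ in the support of $\nu_I$.

For each level $\ell$, Algorithm 1 keeps a list $L_\ell$ of completed intervals, ordered from newest to oldest. With each interval $I$ it stores the position of $I$, the element $g_I$, the three sums $u_{I,a}$ and the three bits $\beta_{I,a}$. It also keeps running values of $g_I$ and $u_{I,a}$, initially zero, for the $h$ intervals that contain the current time.

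---

**Algorithm 1** WindowSketch

**HandleArrival**$(a_t)$

1. Add $\varphi(e_{a_t})$ to $g_I$ for each dyadic interval $I$ containing $t$.
2. For each dyadic interval $I$ that ends at $t$, in order of increasing level $\ell$:
   1. Draw the bits $\beta_{I,a}$. Add $\beta_{I,a}\,g_I$ to $u_{K,a}$ for every $K\supsetneq I$ and every $a$.
   2. Set $\mathcal K\gets\{I\}$.
   3. Scan $L_\ell$ from newest to oldest. Add the scanned interval to $\mathcal K$ unless the current set $\mathcal K$ absorbs it.
   4. Set $L_\ell\gets\mathcal K$.

**Query**$(Q)$

1. Report the sum $Z$ of the values $V_I$ over those pieces $I$ of $Q$ that are still stored.

---

The absorption test only enumerates the $24^{|\mathcal K|}$ outcomes that determine $X$. It needs $O(|\mathcal K|+S)$ bits of workspace, apart from the group operations.

### 3.2 Analysis

We first bound the length of the lists.

**Lemma 5.** Each list $L_\ell$ contains at most $1+17S/\gamma^2$ intervals.

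*Proof.* Let $J_1,\ldots,J_L$ be the list after a scan. Let $U_1,\ldots,U_L$ be independent with $U_i\sim\nu_{J_i}$, and put $X_i:=U_1+\cdots+U_i$. We measure the entropy $H$ in nats. For $i\ge2$, independence gives $H(X_i\mid U_i)=H(X_{i-1})$. So $H(X_i)-H(X_{i-1})$ is the mutual information of $X_i$ and $U_i$. By Pinsker's inequality,
$$H(X_i)-H(X_{i-1})=\sum_v \nu_{J_i}(v)\,\mathrm{KL}(X_{i-1}+v\,\|\,X_i)\ \ge\ 2\sum_v\nu_{J_i}(v)\,\mathrm{TV}(X_{i-1}+v,\,X_i)^2 .$$

The set $\{J_1,\ldots,J_{i-1}\}$ does not absorb $J_i$. Hence the support of $\nu_{J_i}$ contains elements $v\ne v'$ with $\mathrm{TV}(X_{i-1}+v,X_{i-1}+v')>\gamma$. By the triangle inequality, the distances of these two variables to $X_i$ add up to more than $\gamma$, so their squares add up to more than $\gamma^2/2$. Both $v$ and $v'$ have probability at least $1/24$. Thus $H(X_i)-H(X_{i-1})\ge\gamma^2/24$. Since $H(X_L)\le S\ln2$, the lemma follows. ∎

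Next we show that an absorbed interval can be omitted altogether, including its own noise. This is the reason for having three copies of the noise.

**Lemma 6.** If $\mathcal K$ absorbs $I$, and $X$ is as in Definition 4, then $\mathrm{TV}(X+V_I,\,X)\le(m+2)\gamma$. Here $V_I$ is regarded as a fixed element of $G$.

*Proof.* For $s\in G$, put $\|s\|:=\mathrm{TV}(X+s,X)$. Translations preserve total variation distance, so $\|s+s'\|\le\|s\|+\|s'\|$. For the same reason, $\|s\|\le\gamma$ whenever $s$ is the difference of two elements in the support of $\nu_I$.

The element $g_I$ is such a difference, obtained by changing $b$. So is
$$u_{I,1}-u_{I,2}=(u_{I,1}-u_{I,3})-(u_{I,2}-u_{I,3}).$$
Finally, $V_I$ is the sum of $u_{I,1}-u_{I,2}$ and at most $m+1$ copies of $g_I$. ∎

Two difficulties remain. The decisions of the algorithm depend on the same bits that generate the noise. Moreover, the intervals that absorbed $I$ may themselves have been removed later. We handle both by omitting the missing pieces one at a time, starting with the oldest.

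**Lemma 7.** For every fixed stream and query $Q$, the reported element satisfies $\mathrm{TV}(Z,\varphi(y))\le\delta$.

*Proof.* Let $I_1,\ldots,I_p$ be the pieces of $Q=[c,t]$, from oldest to newest. Let $\chi_i$ be 1 if $I_i$ is stored at time $t$, and 0 otherwise. Define
$$Z_j:=\sum_{i\le j}\chi_iV_{I_i}+\sum_{i>j}V_{I_i}.$$
Then $Z_0=\varphi(y)$ by (2), and $Z_p=Z$. We compare $Z_{j-1}$ with $Z_j$. Let $\ell$ be the level of $I_j$.

Suppose that $I_j$ is the root or a left child. In the latter case its parent is not contained in $Q$, so the parent ends after time $t$. In both cases $I_j$ is the newest completed interval of its level. Such an interval is always stored, so $Z_j=Z_{j-1}$.

Now suppose that $I_j$ is a right child. Its parent then starts before time $c$. Hence all older pieces lie strictly inside the sibling of $I_j$, and they have level less than $\ell$.

Let $\mathcal J$ be the set of level-$\ell$ intervals in $Q$ that are newer than $I_j$. We condition on the following information $\mathcal C$:

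- all bits $\beta_{K,a}$ for which $K$ is not contained in any $J\in\mathcal J$;
- for each $J\in\mathcal J$, the unordered triple of the arrays $(\beta_{K,a})_{K\subsetneq J}$, for $a=1,2,3$.

> *Claim.* The information $\mathcal C$ determines the entire history of the lists $L_0,\ldots,L_\ell$. Given $\mathcal C$, the variables $Y_J$ for $J\in\mathcal J$ are independent, and $Y_J$ has distribution $\nu_J$.
>
> *Proof.* Let $K$ have level at most $\ell$. If $K$ is disjoint from all intervals in $\mathcal J$, then $\mathcal C$ contains all bits inside $K$. Otherwise $K\subseteq J$ for some $J\in\mathcal J$, and reordering the three arrays of $J$ only reorders $u_{K,1},u_{K,2},u_{K,3}$. In both cases $\mathcal C$ determines $\nu_K$. The history of a list depends only on the distributions $\nu_K$ of its own level, which proves the first statement.
>
> The three arrays of an interval $J$ are independent and identically distributed. Given their unordered triple, their order is therefore uniform. The bits $\beta_{J,a}$ are not part of $\mathcal C$, and different intervals of $\mathcal J$ involve disjoint sets of bits. This proves the second statement. ◁

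By the claim, $\mathcal C$ determines $\chi_1,\ldots,\chi_j$. It also determines $V_{I_1},\ldots,V_{I_j}$, because these pieces are disjoint from the intervals in $\mathcal J$.

Every $J\in\mathcal J$ lies in a piece $I_i$ with $i>j$. In $\sum_{i>j}V_{I_i}$, the terms $(\beta_{K,1}-\beta_{K,2})g_K$ with $K\subseteq J$ add up to $Y_J$. All terms not accounted for in this way are determined by $\mathcal C$. Hence
$$Z_j=w+\sum_{J\in\mathcal J}Y_J,\qquad Z_{j-1}=Z_j+(1-\chi_j)V_{I_j},$$
where $w$ is determined by $\mathcal C$.

If $\chi_j=1$, the two variables are equal. Otherwise $I_j$ was absorbed, at some time up to $t$, by a set $\mathcal K$ of newer completed intervals of level $\ell$. This set is determined by $\mathcal C$, and $\mathcal K\subseteq\mathcal J$. Given $\mathcal C$, the sum $\sum_{J\in\mathcal K}Y_J$ is distributed as the variable $X$ in Lemma 6, and it is independent of the rest of $Z_j$. Adding an independent variable does not increase total variation distance. So $\mathrm{TV}(Z_{j-1},Z_j)\le(m+2)\gamma$ holds given $\mathcal C$, and therefore also unconditionally.

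At most $h$ pieces are right children. Thus $\mathrm{TV}(Z_0,Z_p)\le h(m+2)\gamma=\delta$. ∎

We obtain our main result.

**Theorem 8 (Simulation of linear sketches).** Let $m>h$ be an integer and let $0<\delta<1$. Suppose that an $S$-bit linear sketch solves a problem up to size $(m+h)W$ with error $\delta_0$. Then there is a sliding-window algorithm that uses
$$O\big(S(S+h)\,h^3m^2/\delta^2\big)$$
bits and has the following guarantee. At any given time, with probability at least $1-\delta_0-\delta$, its answer is acceptable for some $y$ with $(m-h)x\le y\le(m+h)x$.

*Proof.* We run Algorithm 1 and decode $Z$. Correctness follows from Lemmas 3 and 7. By Lemma 5, the $h$ lists together hold $O(hS/\gamma^2)$ intervals, and each interval takes $O(S+h)$ bits. ∎

A problem is *determined by the support* if vectors with the same support have the same acceptable answers.

**Corollary 9.** Fix a constant $\delta>0$. In each of the following cases, a sketch as in Theorem 8 gives a sliding-window algorithm with error $\delta_0+\delta$.

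1. If the problem is determined by the support, take $m=h+1$. The algorithm solves the same problem in $O(S(S+\log W)\log^5W)$ bits.
2. Let $f\ge0$ be nondecreasing in every coordinate, with $f(\lambda x)=\lambda^qf(x)$ for all positive integers $\lambda$ and some fixed $q\ge0$. Suppose that the sketch $\alpha$-approximates $f$. For $0<\eta<1$, take $m=\lceil h/\eta\rceil$. The algorithm approximates $f$ within a factor $\alpha\big(\tfrac{1+\eta}{1-\eta}\big)^q$ in $O(S(S+\log W)\,\eta^{-2}\log^5W)$ bits.

*Proof.* By (1), the vectors $x$ and $y$ have the same support, which gives the first part. In the second part, (1) yields $(m-h)^qf(x)\le f(y)\le(m+h)^qf(x)$. We divide the estimate by $(m-h)^q$. ∎

## 4 A sliding-window algorithm for every dynamic algorithm

We now remove the assumption of linearity.

**Setting.** An *$S$-bit dynamic algorithm* is a random automaton with at most $2^S$ states that reads insertions and deletions. Its transitions and its output may use fresh coins. It *solves a problem up to size $M$ with error $\delta_0$* if it succeeds with probability at least $1-\delta_0$ on every fixed dynamic stream whose final vector has $\ell_1$-norm at most $M$. There is no bound on the length of the stream or on the intermediate frequencies. Linear sketches meet this requirement. Algorithms designed for short or bounded streams need not meet it, and such algorithms can be much smaller than any linear sketch [16].

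The next lemma follows the approach of [1, 11, 19]. Its proof is in the appendix.

**Lemma 10.** Suppose that an $S$-bit dynamic algorithm solves a problem up to size $M$ with error $\delta_0$. Then, for every $\delta>0$, an $S$-bit linear sketch solves it up to size $M$ with error $\delta_0+\delta$.

Applying Lemma 10 and Theorem 8, each with parameter $\delta/2$, gives the following.

**Theorem 11 (Simulation of dynamic algorithms).** Theorem 8 and Corollary 9 remain true if the linear sketch is replaced by an $S$-bit dynamic algorithm.

In particular, consider a problem that is determined by the support. If it has a dynamic algorithm with polylogarithmic space, then it has a sliding-window algorithm with polylogarithmic space. The algorithm obtained through Lemma 10 is an automaton, and it need not have an efficient description.

## 5 Lower bounds

We reduce from the Augmented Index problem. Alice has a string of $L$ bits. Bob has a position and all bits after that position, and he must output the bit at his position. Any one-way protocol with public coins and error at most $1/3$ uses $\Omega(L)$ bits [6, 20].

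### 5.1 The quadratic overhead is needed

**Theorem 12 (Lower bound on the overhead).** For every $W\ge2$ there is a query problem, determined by the support, with the following properties. A linear sketch with $S=O(W\log W)$ bits solves it up to size $W^3$ with error at most $W^{-3}$. Every sliding-window algorithm that solves it with error at most $1/3$ uses $\Omega(W^2)=\Omega(S^2/\log^2S)$ bits.

*Proof.* Let $p$ be a prime with $W^3<p\le2W^3$. The items are the vectors in $\mathbb{F}_p^{2W}$. A query is a vector $q$, and it asks whether all items present are orthogonal to $q$.

For the sketch, choose independent uniform coefficients $\rho_v\in\mathbb{F}_p$ and let $\varphi(y):=\sum_vy_v\rho_v\,v$. This takes $S=\lceil 2W\log_2p\rceil$ bits. If all items present are orthogonal to $q$, then $\langle q,\varphi(y)\rangle=0$. Otherwise this inner product is uniform in $\mathbb{F}_p$, because every frequency is less than $p$.

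For the lower bound, Alice writes $W^2$ bits row by row into a $W\times W$ matrix $B$. She inserts $v_i:=(e_i,B_i)$ for $i=1,\ldots,W$, where $B_i$ is row $i$, and sends the memory state to Bob. Bob wants $B_{ij}$ and knows all later rows. He inserts $i-1$ zero vectors, so the nonzero items in the window are $v_i,\ldots,v_W$. He then asks the query
$$q:=\Big(-\sum_{i'>i}B_{i'j}\,e_{i'},\ \ e_j\Big).$$
We have $\langle q,v_{i'}\rangle=0$ for $i'>i$, and $\langle q,v_i\rangle=B_{ij}$. The answer therefore reveals $B_{ij}$. ∎

### 5.2 The perturbation is needed

The next observation is a form of the lower bound for exact counting in [9].

**Lemma 13.** Let every item be red or blue. The parity of the number of red items has a one-bit linear sketch. Computing it over a sliding window with error at most $1/3$ requires $\Omega(W)$ bits, even if no item occurs twice.

*Proof.* Alice encodes $W$ bits as the colors of $W$ distinct items. Bob inserts $i-1$ new blue items. The parity, together with the bits after position $i$, reveals bit $i$. ∎

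So no general simulation can keep the frequencies exact. Moreover, on inputs without repeated items this parity is a function of the support. Hence Corollary 9 really needs a sketch that is correct when items are repeated.

## 6 More sliding-window algorithms

For two common kinds of sketches, the noise can be chosen so that its distribution has a short explicit description. This gives polynomial update time, given access to the columns of the sketching matrix.

### 6.1 Sketches over a prime field

**Theorem 14 (Prime fields).** Let $A\in\mathbb{F}_p^{r\times N}$ be random. Suppose that for every fixed $y\in\mathbb{F}_p^N$, decoding $Ay$ gives an acceptable answer for the support of $y$ with probability at least $1-\delta_0$. Then the problem has a sliding-window algorithm that stores at most $r$ items with their arrival times and has error at most $\delta_0+W/p$.

*Proof.* We store each new item. We then remove, one at a time, any stored item whose column of $A$ lies in the span of the columns of the newer stored items. The remaining columns are linearly independent, so there are at most $r$ of them. A removal does not change the span of the stored columns of any suffix. Hence the stored items in the window span the same space $U$ as all items in the window.

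To answer a query, we decode a uniformly random element of $U$. This element is distributed as $Ay$, where $y$ has independent uniform entries on the support of $x$ and is zero elsewhere. The vector $y$ is independent of $A$. It has the same support as $x$ with probability at least $1-W/p$. ∎

### 6.2 Sketches over the reals

Let $A\in\mathbb{Z}^{r\times N}$ have entries of absolute value at most $2^b$, and let $0<\eta,\delta<1$. We now use Gaussian noise:
$$y:=x+\zeta\sum_{J\subseteq Q}\xi_J\,x_J,\qquad \zeta^2:=\frac{\eta^2}{2h\ln(2n/\delta)},$$
where the $\xi_J$ are independent standard normal variables. The weight added to one arrival is normal with variance at most $h\zeta^2$. It exceeds $\eta$ in absolute value with probability at most $\delta/n$. Thus, with probability at least $1-\delta$,
$$(1-\eta)x\le y\le(1+\eta)x. \tag{3}$$

Put $g_J:=Ax_J$. At time $t$, define for $c\le t+1$
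$$\mu_c:=Ax_{[c,t]},\qquad \Sigma_c:=\sum_{J\subseteq[c,t]}g_Jg_J^{\mathsf T}.$$
For $Q=[c,t]$, the vector $Ay$ has distribution $\mathcal N(\mu_c,\zeta^2\Sigma_c)$. Let $\theta$ be the largest power of two that is at most $\min(\delta/\sqrt r,\ \delta^2\zeta^2/h)$.

We store the pair $(\mu_c,\Sigma_c)$ for a set of *checkpoints* $c$, initially only $c=1$. At time $t$, the following positions are *protected*: the positions $1$ and $t+1$, and the positions $s$ and $s+1$ for every dyadic interval $[s,e]$ with $s\le t<e$. We write $\preceq$ for the positive semidefinite order.

---

**Algorithm 2** GaussianWindowSketch

**HandleArrival**$(a_t)$

1. Create checkpoint $t+1$ with zero data. Add $Ae_{a_t}$ to $\mu_c$ for every checkpoint $c\le t$.
2. For each dyadic interval $[s,t]$, add $\mu_s\mu_s^{\mathsf T}$ to $\Sigma_c$ for every checkpoint $c\le s$.
3. While there are consecutive checkpoints $c<c'<c''$ with $c'$ unprotected and $\Sigma_c\preceq(1+\theta)\Sigma_{c''}$, delete $c'$.

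**Query**$([c,t])$

1. Let $c^+$ be the first checkpoint with $c^+\ge c$. Report the distribution $\mathcal N(\mu_{c^+},\zeta^2\Sigma_{c^+})$.

---

**Theorem 15 (Real sketches).** Algorithm 2 is deterministic, and its space and update time are polynomial in $r$, $b$, $\log W$, $1/\eta$ and $1/\delta$. The reported distribution is within total variation distance $\delta$ of the distribution of $Ay$.

Consequently, suppose that a sketch with a random matrix $A$ has error $\delta_0$ on every fixed nonnegative real vector. Then decoding a sample gives, with probability at least $1-\delta_0-2\delta$, an answer acceptable for some $y$ satisfying (3).

*Proof.* We maintain the invariant that consecutive checkpoints $c<c'$ satisfy $c'=c+1$ or $\Sigma_c\preceq(1+\theta)\Sigma_{c'}$. Steps 1 and 3 clearly preserve it. In Step 2, both $s$ and $s+1$ are checkpoints, by the protection rule. So two consecutive checkpoints with $c'>c+1$ either both receive the positive semidefinite term or both do not. This also preserves the invariant.

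We next bound the number of checkpoints. At most $2h+2$ are protected. Every other checkpoint has neighbors $c<c''$ with $\Sigma_{c''}\preceq\Sigma_c$ and $\Sigma_c\not\preceq(1+\theta)\Sigma_{c''}$. Then either $\Sigma_c$ has larger rank than $\Sigma_{c''}$, or the two have the same range and the product of the nonzero eigenvalues grows by a factor more than $1+\theta$.

This product is a positive integer, since up to sign it is a coefficient of the characteristic polynomial. It is at most $(2n^3r4^b)^r$, since the trace is at most $2n^3r4^b$. The rank takes at most $r+1$ values. Considering alternate checkpoints, we see that their total number is $O(h+r^2(b+h+\log r)/\theta)$. All stored numbers are integers with $O(b+h)$ bits, and the test in Step 3 takes polynomial time.

Now consider a query. If $c$ is a checkpoint, the reported distribution is exact. Otherwise put $\Sigma:=\Sigma_{c^+}$. The invariant gives $\Sigma\preceq\Sigma_c\preceq(1+\theta)\Sigma$. The vector $v:=\mu_c-\mu_{c^+}$ is the sum of $g_J$ over the at most $2h$ pieces $J$ of $[c,c^+-1]$. By the Cauchy–Schwarz inequality,
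$$vv^{\mathsf T}\ \preceq\ 2h\sum_Jg_Jg_J^{\mathsf T}\ \preceq\ 2h(\Sigma_c-\Sigma)\ \preceq\ 2h\theta\,\Sigma .$$
So $v$ lies in the range of $\Sigma$, and $v^{\mathsf T}\Sigma^{-1}v\le2h\theta$, where the inverse is taken on this range.

The two normal distributions are therefore supported on the same affine subspace. Let $\lambda_i\in[1,1+\theta]$ be the eigenvalues of $\Sigma^{-1/2}\Sigma_c\Sigma^{-1/2}$ on the range of $\Sigma$. The divergence of the true distribution from the reported one is
$$\frac12\sum_i(\lambda_i-1-\ln\lambda_i)+\frac{v^{\mathsf T}\Sigma^{-1}v}{2\zeta^2}\ \le\ \frac{r\theta^2}{4}+\frac{h\theta}{\zeta^2}\ \le\ 2\delta^2 .$$
Pinsker's inequality bounds their total variation distance by $\delta$. The last statement follows as in Lemma 3, using (3). ∎

The summary uses exact integer arithmetic. Real numbers are needed only to draw and decode the final sample.

### 6.3 $k$-Center clustering with outliers

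Let the items be points of $[\Delta]^d$, where $d$ is a constant. Let $\mathrm{opt}_{k,z}$ be the smallest radius for which $k$ Euclidean balls cover all but $z$ points of the window. Points are counted with multiplicity.

**Theorem 16 ($k$-center with outliers).** For $0<\varepsilon,\eta<1$, there is a sliding-window algorithm whose space and update time are polynomial in $k/\varepsilon^d$, $1/\eta$, $\log\Delta$ and $\log W$. With probability at least $2/3$, it reports $k$ balls of radius at most $(1+\varepsilon)\,\mathrm{opt}_{k,z}$ that leave at most $(1+\eta)z$ points of the window uncovered.

*Proof.* We construct a sketch for nonnegative real weights $y$ and apply Theorem 15.

Partition $[\Delta]^d$ by the grids of side length $2^i$, for $0\le i\le\lceil\log_2\Delta\rceil$. We regard a cell as the set of its points, so the finest cells have diameter zero. For $\rho\ge0$, let $\mathcal G(\rho)$ be the coarsest grid whose cells have diameter at most $\varepsilon\rho$. Any $k$ balls of radius $\rho$ meet at most $\kappa=O(k/\varepsilon^d)$ cells of $\mathcal G(\rho)$.

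For each grid, choose $D=O(\kappa\eta^{-1}\log\Delta)$ hash functions independently from a pairwise independent family. Each maps the cells to $\Theta(\kappa/\eta)$ buckets, with collision probability at most $\eta/(2\kappa)$. The sketch stores the total weight in every bucket.

Consider a set $F$ of at most $\kappa$ cells and a cell $u\notin F$. By a Chernoff bound, the probability that $u$ shares a bucket with a cell of $F$ under more than $\eta D$ functions is at most $e^{-\eta D/6}$. By a union bound, with probability at least $9/10$ this happens for no grid, no $F$ and no $u$.

For each hash function, take the total weight of the buckets that contain no cell of $F$. Let $T(F)$ be the average of these $D$ totals, and let $\mathrm{out}_y(F)$ be the weight outside the cells of $F$. Then
$$(1-\eta)\,\mathrm{out}_y(F)\le T(F)\le\mathrm{out}_y(F).$$

The decoder considers the radii $\rho\in\{0\}\cup\{(1+\varepsilon)^j/2:j\ge0\}$. By exhaustive search, it finds the smallest $\rho$ for which some $k$ balls of radius $\rho$ meet a set $F$ of cells of $\mathcal G(\rho)$ with $T(F)\le(1+\eta)z$. It enlarges these balls to radius $(1+\varepsilon)\rho$, so that they cover $F$.

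Suppose that $y$ satisfies (3). For every $\rho\ge\mathrm{opt}_{k,z}$, the optimal centers pass the test. A positive optimum is at least $1/2$, so the decoder finds $\rho\le(1+\varepsilon)\mathrm{opt}_{k,z}$. The number of uncovered points is at most $(1+\eta)z/(1-\eta)^2$. Rescaling $\varepsilon$ and $\eta$ by constant factors finishes the proof. ∎

Thus the factor $z$ in the sliding-window lower bound of [2] disappears once a small relative slack in the number of outliers is allowed.

## A Omitted proofs

### Proof of Lemma 10

A *word* is a finite sequence of insertions and deletions. Its *sum* is its net effect in $\mathbb{Z}^N$, and it is *balanced* if its sum is zero. For a word $u$, let $\bar u$ be any word with the opposite sum.

Fix an automaton. Write $q\xrightarrow{u}q'$ if reading $u$ from state $q$ leads to $q'$ with positive probability. Write $q\to q'$ if this holds for some balanced word. Call $q$ *recurrent* if $q\to q'$ always implies $q'\to q$. The recurrent states split into *classes* of mutually reachable states, and a balanced word never leads out of a class.

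> *Claim.* Let $q$ belong to a class $C$, and let $q\xrightarrow{u}q_1$. Then $q_1$ is recurrent, and its class depends only on $C$ and the sum of $u$.
>
> *Proof.* Let $R$ be the set of states reachable from $C$ by words with the same sum as $u$. Balanced words do not lead out of $R$. Take any $q_2,q_3\in R$. There are a state $q'\in C$ and a word $u'$ with the same sum as $u$ such that $q'\xrightarrow{u'}q_3$. Reading $\bar u$ from $q_2$ leads into $C$, because it completes a balanced word that started in $C$. From there a balanced word $w$ leads to $q'$. The word $\bar u\,w\,u'$ is balanced, so $q_2\to q_3$. Hence $R$ is a class. ◁

Denote this class by $C+v$, where $v$ is the sum of $u$. Then $C+0=C$ and $(C+v)+v'=C+(v+v')$, so $\mathbb{Z}^N$ acts on the classes. Let $\Lambda_C$ be the stabilizer of $C$. The group $\mathbb{Z}^N/\Lambda_C$ is in bijection with the orbit of $C$, so it has at most $2^S$ elements.

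There are finitely many patterns of possible transitions on $2^S$ states. Hence there is a number $\ell$ such that, in every automaton, each relation $q\to q'$ is witnessed by a balanced word of length at most $\ell$. Consider the Markov chain whose step reads a uniformly random balanced word of length at most $\ell$. Its closed classes are the classes above. It is aperiodic, because the empty word is allowed.

We can therefore choose $T$ such that, with probability at least $1-\delta/3$ over the automaton, both of the following hold:

- From any state, $T$ steps reach a recurrent state with probability at least $1-\delta/3$.
- From any recurrent state, $T$ steps give a distribution within total variation distance $\delta/3$ of the stationary distribution of its class.

For $y\in\mathbb{N}^N$ with $\|y\|_1\le M$, consider the following random stream.

1. Insert every item $\ell$ times.
2. Perform $T$ steps of the chain.
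3. Insert $y$.
4. Perform $T$ more steps of the chain.
5. Delete every item $\ell$ times.

No frequency becomes negative, and the final vector is $y$. The stream is independent of the randomness of the algorithm. So the algorithm succeeds on it with probability at least $1-\delta_0$.

To construct the sketch, draw the automaton and run phases 1 and 2. If the resulting state is not recurrent, use the trivial group and any decoder. Otherwise let $C$ be its class, and put $\varphi(y):=y+\Lambda_C$. This value determines the class $C+y$. The decoder draws a state from the stationary distribution of $C+y$, runs phase 5, and returns the output of the automaton.

By the claim, the real execution is in the class $C+y$ after phase 3. By the choice of $T$, its state after phase 4 can be coupled with the decoder's sample so that the two agree, except with total probability at most $\delta$. The sketch thus has error at most $\delta_0+\delta$. ∎
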